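# Smooth transonic Euler flows with large vorticity in de Laval nozzles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the direct problem for slowly varying de Laval nozzles with a nondegenerate throat, for the full steady Euler equations without external force. The flows are $C^\infty$ up to the wall, subsonic upstream and supersonic at the exit, and they cross the sonic surface with positive acceleration. In three dimensions the cross-sections are arbitrary when the incoming total pressure is nearly uniform. In planar and round nozzles, and in their non-symmetric perturbations, the incoming shear may be arbitrarily large. The flow and its mass flux are locally unique and depend smoothly on the wall and on the incoming profile. This answers a question of Weng and Xin and justifies the hydraulic theory of choked nozzles.

## 1. Introduction

### 1.1 The problem and previous results

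We study the steady Euler equations of a polytropic gas, with $\gamma>1$:

$$\operatorname{div}(\rho\mathbf u)=0,\qquad \rho(\mathbf u\cdot\nabla)\mathbf u+\nabla p=0,\qquad \mathbf u\cdot\nabla(p\rho^{-\gamma})=0. \tag{1.1}$$

A flow in a converging–diverging nozzle is of *Meyer type* if it accelerates smoothly from subsonic to supersonic speed. Examples are classically produced by inverse methods, in which the walls are read off from the solution. The *direct problem*, with prescribed walls, goes back at least to Frankl [6]; see also [3, 4]. The best results known to me are the following.

* Wang and Xin [15] construct planar *irrotational* Meyer flows when the throat is very flat (wall curvature $o(x^2)$). The sonic curve lies at the throat and the acceleration vanishes on it.
* Kuz'min [11] proves a planar perturbation theorem around a *given* flow with positive acceleration.
* Flows with positive acceleration are known in models that replace the curved wall by a Riemannian metric [20], an area factor [16], or an external force in a straight cylinder [17, 19]. In three dimensions these flows are irrotational or Beltrami. General vorticity is left open in [17] because of a loss of derivatives.
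* Weng and Yang [18] obtain three-dimensional rotational transonic flows near spiral flows in a periodic annular cylinder, where there are no walls.

Weng and Xin [16, §1.1] ask:

> *Do there exist smooth transonic flows of Meyer type in De Laval nozzles with nonzero vorticity and positive acceleration at the set of sonic points near the throat of the nozzle?*

They answer this for a quasi-two-dimensional model. We answer it for (1.1), in two and three dimensions.

### 1.2 Setting

**The nozzle.** Let $d\ge1$; the physical cases are $d=1,2$. Let $\Sigma\subset\mathbb R^d$ be a bounded connected smooth domain with normal $\nu$. Fix $x_-<0<L$ and put $Q=(-\infty,L)\times\Sigma$. We write $\langle\cdot\rangle$ for the average over $\Sigma$.

Let $\Phi:\overline Q\to\mathbb R^d$ be smooth, with each $\Phi(x,\cdot)$ an embedding and $\Phi(x,a)=a$ for $x\le x_-$. Put $\Sigma_x=\Phi(x,\Sigma)$ and $\mathcal A(x)=|\Sigma_x|$. We call $\Phi$ a *de Laval nozzle* if

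$$\mathcal A'<0\ \text{ on }(x_-,0),\qquad \mathcal A'>0\ \text{ on }(0,L],\qquad \mathcal A''(0)>0 .$$

The physical domain is

$$\Omega_\varepsilon=\{(X,y):\ X<L/\varepsilon,\ y\in\Sigma_{\varepsilon X}\}.$$

The sections may change shape, and the contraction ratio is not restricted.

**The gas.** The Bernoulli constant $B$ and the total pressure $p_t$ are constant on streamlines. A *profile* is a pair of positive functions $B,p_t\in C^\infty(\overline\Sigma)$. Put $\kappa=(\gamma-1)/\gamma$. On the streamline labelled $a$, the speed and density at pressure $p\in(0,p_t)$ are

$$q(p,a)=\sqrt{2B\big(1-(p/p_t)^\kappa\big)},\qquad \rho(p,a)=\frac{p^{1/\gamma}p_t^{\kappa}}{\kappa B}.$$

Let $\sigma=1/(\rho q)$, and let $M^2=\rho q^2/(\gamma p)$ be the squared Mach number. Differentiation gives

$$q_p=-\sigma,\qquad \sigma_p=\frac{1-M^2}{\rho^2q^3},\qquad \sigma_{pp}=\frac{3-3M^2+(\gamma+1)M^4}{\rho^3q^5}>0. \tag{1.2}$$

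The state is subsonic exactly when $p>\vartheta p_t$, where $\vartheta=(2/(\gamma+1))^{1/\kappa}$.

**Problem (N).** Find a solution of (1.1) in $\Omega_\varepsilon$ that has positive axial velocity, is tangent to the wall, and tends as $X\to-\infty$ to a parallel flow with the given profile and a constant pressure $p_-$.

The number $p_-$, equivalently the mass flux, is unknown. No condition is imposed at the exit.

We call the profile *admissible* for the nozzle if there is a number $p_-^0$ such that, with $\mathcal F(p)=\int_\Sigma\sigma(p,a)/\sigma(p_-^0,a)\,da$,

$$\vartheta\max p_t<p_-^0<\min p_t,\qquad \min\mathcal F=\mathcal A(0),\qquad \mathcal F(\vartheta\min p_t)<\mathcal A(L). \tag{1.3}$$

These are the conditions of hydraulic theory [2] for a subsonic inflow, a choked throat and a supersonic exit.

If $p_t$ is constant, then $\min\mathcal F=\mathcal F(\vartheta p_t)$ runs through $(0,|\Sigma|)$ as $p^0_-$ varies. Such a profile is therefore admissible for every de Laval nozzle. Also, *every* smooth subsonic parallel flow with positive velocity is admissible for all nozzles with the corresponding throat area and a wide enough exit.

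Assume (1.3). By (1.2), $\mathcal F''>0$, and the minimum of $\mathcal F$ is attained at some $p_c\in[\vartheta\min p_t,\vartheta\max p_t]$. Define $p_0(x)$ by

$$\operatorname{sgn}(p_c-p_0)\sqrt{\mathcal F(p_0)-\mathcal A(0)}=\operatorname{sgn}(x)\sqrt{\mathcal A(x)-\mathcal A(0)} .$$

Both minima are nondegenerate, so $p_0$ is smooth, and

$$p_0=p_-^0\ \text{ for }x\le x_-,\qquad p_0'<0\ \text{ on }(x_-,L],\qquad p_0(0)=p_c,\qquad p_0(L)<\vartheta\min p_t. \tag{1.4}$$

### 1.3 Streamline form

Write the streamlines as $y=\eta(x,a)$, where $x=\varepsilon X$ and $\eta(x,\cdot):\overline\Sigma\to\overline{\Sigma_x}$ is a diffeomorphism tending to the identity as $x\to-\infty$. From now on $\nabla$ and $\operatorname{div}$ act in $a$. Put

$$F=\nabla\eta,\qquad J=\det F,\qquad w=\sqrt{1+\varepsilon^2|\eta_x|^2},\qquad p=\bar p(x)+\varepsilon^2\pi(x,a),\quad\langle\pi\rangle=0 .$$

The velocity is $\mathbf u=(q/w)(1,\varepsilon\eta_x)$. Problem (N) becomes

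$$\mathcal N_1:=\frac1{\sigma w}\partial_x\Big(\frac qw\eta_x\Big)+F^{-T}\nabla\pi=0,\qquad \mathcal N_2:=\log\frac{J\,\sigma(p_-,a)}{\sigma(p,a)\,w}=0. \tag{1.5}$$

Indeed, conservation of mass says that $J\rho q/w$ is independent of $x$, which is $\mathcal N_2=0$. The transverse momentum equation is $\varepsilon^2\mathcal N_1=0$. The momentum equation along $\mathbf u$ is $q_p=-\sigma$. The entropy equation and the slip condition are built in.

A *slender flow* is a smooth solution $(\eta_0,\pi_0)$ of (1.5) with $\varepsilon=0$, $p=p_0$ and $p_-=p_-^0$, such that $\eta_0=a$ and $\pi_0=0$ for $x\le x_-$. As above, $\eta_0(x,\cdot)$ is a diffeomorphism onto $\overline{\Sigma_x}$ and $\langle\pi_0\rangle=0$.

### 1.4 Results

For $\lambda>0$ put $\|u\|_n=\|e^{-\lambda x}u\|_{H^n(Q)}$. Let $\mathcal X$ be the Fréchet space of functions, scalar or vector valued, for which all these norms are finite.

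**Theorem 1.** *Let $\Phi$ be a de Laval nozzle and $(B,p_t)$ an admissible profile. Assume one of the following:*

* *(a) $p_t$ is constant, while $d$, $\Phi$ and $B$ are arbitrary;*
* *(b) $d=1$;*
* *(c) the sections $\Sigma_x$ are balls centred at $0$ and $p_t$ is radial;*
* *(d) more generally, a slender flow exists.*

*Then there are $\lambda,\delta_0,\delta_1>0$ and an integer $n$ with the following property. Let $0<\varepsilon<\delta_0$, and let $\tilde\Phi\in\Phi+\mathcal X$ and $\tilde B,\tilde p_t\in C^\infty(\overline\Sigma)$ satisfy*

$$\|\tilde\Phi-\Phi\|_n+\|(\tilde B-B,\tilde p_t-p_t)\|_{C^n}<\delta_0 ,$$

*with no symmetry assumed. Then Problem (N) for $(\tilde\Phi,\tilde B,\tilde p_t)$ has a solution that is $C^\infty$ up to the boundary, and the following hold.*

1. ***Meyer type.*** *The sonic set is a smooth hypersurface met exactly once by each streamline. The flow is subsonic before it and supersonic after it, and $\mathbf u\cdot\nabla_{X,y}|\mathbf u|\ge\varepsilon/C$ on it.*
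2. ***Local uniqueness.*** *Put $c=p_--p_-^0$ and $U=(\eta-\eta_0,\ \bar p-p_0-c,\ \pi-\pi_0)$. The solution satisfies $U\in\mathcal X$ and $\|U\|_n+|c|<\delta_1$, and it is the only solution that does so.*
3. ***Structural stability.*** *$(U,c)$ is a smooth function of $(\varepsilon,\tilde\Phi,\tilde B,\tilde p_t)$, and it extends smoothly and evenly to $|\varepsilon|<\delta_0$. For the unperturbed data, the flow has a complete asymptotic expansion in powers of $\varepsilon^2$ whose leading term is the slender flow.*

The size $\delta_0$ of the perturbations is independent of $\varepsilon$. So (a) gives three-dimensional flows with general small shear in slowly varying de Laval nozzles of any shape, and (b) and (c) give flows with large shear.

Isentropic flows correspond to $p_t^\kappa/B=\text{const}$. For them $\mathbf u\times\operatorname{curl}\mathbf u=\nabla_{X,y}B$, so the vorticity is nonzero along every streamline with $\nabla B(a)\ne0$. This answers the question of [16].

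The theorem also justifies the classical formal throat expansions [8, 10, 14]. Here are their first terms.

**Corollary 2.** *Let $B$ and $p_t$ be constant and $\Sigma_x=\{|y|<R(x)\}$. Put $R_0=R(0)$ and $\varkappa=\varepsilon^2R_0R''(0)$, the ratio of the throat radius to the wall's radius of curvature. The sonic surface is*

$$\frac X{R_0}=\frac12\sqrt{\frac{(\gamma+1)\varkappa}{d}}\Big(\frac d{d+2}-\frac{|y|^2}{R_0^2}\Big)+O(\varepsilon^3).$$

*The ratio of the mass flux to its one-dimensional value is $1-\frac{\gamma+1}{90}\varkappa^2+O(\varepsilon^6)$ for $d=1$, and $1-\frac{\gamma+1}{96}\varkappa^2+O(\varepsilon^6)$ for $d=2$.*

We do not treat rapidly varying nozzles, upstream swirl or shocks, and the uniqueness is local. For large variations of $p_t$ in a three-dimensional nozzle that is far from round, existence is reduced to hypothesis (d).

**Method.** In streamline coordinates, the coefficient that changes sign at the sonic surface is a multiple of $-\sigma_p$. By (1.2) and (1.4) it increases along *every* streamline, whatever the shear. This gives a symmetric positive system in the sense of Friedrichs [5], even on sections that are partly subsonic and partly supersonic. That system controls the pressure, but only $\varepsilon$ times the displacement of the streamlines. We recover the displacement from an elliptic–Volterra problem on the sections, which carries the vorticity. One scalar solvability condition remains, and it fixes the mass flux.

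The estimates are tame and uniform down to $\varepsilon=0$, so the Nash–Moser theorem applies. Positive acceleration is also the source of coercivity in [11, 16, 19], and [17] suggests trying a Nash–Moser scheme.

## 2. Slender flows

We show that each of (a), (b) and (c) implies (d). Both $q$ and $\sigma$ equal $\sqrt B$ times a function of $(p,p_t)$. So $B$ cancels from (1.5), which is the Munk–Prim principle [13], and in this section we may take $B=1$.

Put $J_0=\sigma(p_0,a)/\sigma(p_-^0,a)$, so that $\int_\Sigma J_0\,da=\mathcal A(x)$. We need $\eta_0$ with Jacobian $J_0$ such that

$$F_0^T\sigma^{-1}\partial_x(q\,\partial_x\eta_0)\quad\text{is a gradient in }a. \tag{2.1}$$

**(a)** Here $q$, $\sigma$ and $J_0=\mathcal A/|\Sigma|$ depend only on $x$. Solve

$$\Delta_y\psi=\mathcal A'/\mathcal A\ \text{ in }\Sigma_x,$$

with the normal derivative of $\psi$ equal to the normal component of $\Phi_x$ on $\partial\Sigma_x$. The compatibility condition holds, because that normal component integrates to $\mathcal A'$.

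The field $(1,\nabla_y\psi)$ is smooth and tangent to the wall. Its flow $\partial_x\eta_0=\nabla_y\psi(x,\eta_0)$, starting from the identity at $x_-$, maps $\Sigma$ onto $\Sigma_x$ with Jacobian $J_0$. Moreover

$$\partial_x(q\,\partial_x\eta_0)=\nabla_y\big(\partial_x(q\psi)+\tfrac12q|\nabla_y\psi|^2\big)\circ\eta_0,$$

which gives (2.1).

**(b)** If $\Sigma=(a_0,a_1)$, take $\eta_0=\Phi(x,a_0)+\int_{a_0}^aJ_0$. Condition (2.1) is automatic.

**(c)** Take $\eta_0=a\,\big(d\int_0^1J_0(x,ta)\,t^{d-1}dt\big)^{1/d}$. It has Jacobian $J_0$ and maps $\Sigma$ onto the centred ball of volume $\mathcal A(x)$. The field in (2.1) is smooth and radially symmetric, hence a gradient.

## 3. The nonlinear map and its linearization

Fix a slender flow. In this section $\lambda>0$ is arbitrary. We use three subspaces of $\mathcal X$:

* $\mathcal X_\tau$, the vector fields with $z\cdot\nu=0$ on $\partial\Sigma$;
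* $\overline{\mathcal X}$, the functions of $x$ alone;
* $\mathcal X_0$, the functions with zero average on every section.

These are tame spaces in the sense of Hamilton [9]. By Stein's extension theorem, $\mathcal X\cong H^\infty(Q)$ is a tame direct summand of $H^\infty(\mathbb R^{1+d})$, which is tame by dyadic Fourier decomposition. Each of the three subspaces is the range of a tame projection.

The perturbed sections are $(\eta_0+\Psi)(x,\Sigma)$, where $\Psi=(\tilde\Phi-\Phi)\circ\Phi^{-1}\circ\eta_0\in\mathcal X$ and the compositions are in $a$.

Choose a Riemannian metric on $\mathbb R^d$ that is a product near $\partial\Sigma$, so that $\partial\Sigma$ is totally geodesic. The maps $a\mapsto\exp_az(a)$, with $z$ small and tangent to $\partial\Sigma$, are then exactly the diffeomorphisms of $\overline\Sigma$ near the identity.

Our parameters are $\mathfrak d=(\varepsilon,\Psi,\tilde B,\tilde p_t)$. Our unknown is $\mathfrak u=(z,p_1,\pi_1,c)\in\mathcal X_\tau\times\overline{\mathcal X}\times\mathcal X_0\times\mathbb R$, and we set

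$$\eta=(\eta_0+\Psi)(x,\exp_az),\qquad \pi=\pi_0+\pi_1,\qquad p=p_0+c+p_1+\varepsilon^2\pi,\qquad p_-=p_-^0+c .$$

Then (1.5) defines a map $\mathcal N(\mathfrak d,\mathfrak u)$ near the *base point* $\mathfrak d=(0,0,B,p_t)$, $\mathfrak u=0$, where it vanishes.

The map $\mathcal N$ is built from derivatives, products, smooth functions, and composition with diffeomorphisms that preserve $x$. For $x\le x_-$ it vanishes whenever $\Psi,z,p_1,\pi_1$ vanish, for all values of the other variables. By the usual product and composition inequalities, $\mathcal N$ is therefore a smooth tame map into $\mathcal X$.

**Lemma 3.** *Near the base point, after invertible smooth tame changes of the unknown and of the right side, the equation $D_{\mathfrak u}\mathcal N\,\dot{\mathfrak u}=\text{given}$ takes the form*

$$\begin{aligned}G\zeta_{xx}+bP_x+D_1\zeta_x+D_2\zeta+D_3P+\nabla\varpi+\dot c\,e_1&=f,\\ \operatorname{div}\zeta+kP+\varepsilon^2(b\cdot\zeta_x+D_4\cdot\zeta)+\dot c\,e_2&=g,\end{aligned} \tag{3.1}$$

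*where $P=\bar P+\varepsilon^2\varpi$ and $(\zeta,\bar P,\varpi,\dot c)\in\mathcal X_\tau\times\overline{\mathcal X}\times\mathcal X_0\times\mathbb R$. The matrix $G$ is symmetric and uniformly positive. The coefficients are smooth tame functions of $(\mathfrak d,\mathfrak u)$, with $G,k\in C_b^\infty(\overline Q)$ and $G_x,k_x,b,D_i,e_i\in\mathcal X$.*

*Proof.* Let $\xi=\dot\eta$ and $\alpha=\nabla\pi/J$. Put

$$\zeta=JF^{-1}\xi,\qquad \varpi=\dot\pi_1-\alpha\cdot\zeta+\langle\alpha\cdot\zeta\rangle,\qquad \bar P=\dot p_1-\varepsilon^2\langle\alpha\cdot\zeta\rangle .$$

The function $\varpi$ is Alinhac's good unknown [1]. The field $\zeta$ is an invertible matrix times $\dot z$. Each of the two is tangent to $\partial\Sigma$ exactly when $\xi$ is tangent to the boundary of the section.

We have $\dot p=\dot c+P+\varepsilon^2\alpha\cdot\zeta$ and $\dot w=\varepsilon^2\eta_x\cdot\xi_x/w$. Piola's identity gives $\dot J=\operatorname{div}\zeta$. With $\nabla_y=F^{-T}\nabla$, the variation of $\nabla_y\pi$ is $\nabla_y\varpi+(\nabla_y^2\pi)\xi$. Writing $\Pi=\mathrm{Id}-\varepsilon^2w^{-2}\eta_x\otimes\eta_x$, we obtain

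$$\dot{\mathcal N}_1=\frac1{\sigma w}\Big[\partial_x\Big(\frac qw\Pi\xi_x-\frac\sigma w\eta_x\dot p\Big)-\Big(\frac{\sigma_p}\sigma\dot p+\frac{\dot w}w\Big)\partial_x\Big(\frac qw\eta_x\Big)\Big]+\nabla_y\varpi+(\nabla_y^2\pi)\xi,$$

$$J\dot{\mathcal N}_2=\operatorname{div}\zeta-J\frac{\sigma_p}{\sigma}\dot p-\varepsilon^2\frac J{w^2}\eta_x\cdot\xi_x+J\frac{\sigma_p}\sigma(p_-,a)\,\dot c .$$

Substitute $\xi=F\zeta/J$, and put $f=F^T\dot{\mathcal N}_1$ and $g=J\dot{\mathcal N}_2$. This gives (3.1), with the same $b$ in both equations:

$$G=\frac{q\,F^T\Pi F}{\sigma w^2J},\quad b=-\frac{F^T\eta_x}{w^2},\quad k=-J\frac{\sigma_p}\sigma,\quad e_1=D_3,\quad e_2=k+J\frac{\sigma_p}\sigma(p_-,a).$$

Every term of $G_x,k_x,b,D_i,e_i$ contains a factor $\eta_x$, $\pi$ or $p-p_-$, or a derivative of one of these. All such factors lie in $\mathcal X$. ∎

A superscript $0$ denotes the coefficients at the base point. They do not depend on $\lambda$, and they are independent of $x$ for $x\le x_-$. Since $k^0=-\sigma_p(p_0,a)/\sigma(p_-^0,a)$, (1.2)–(1.4) give

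$$k^0<0\ \text{ for }x\le x_-,\qquad k^0_x>0\ \text{ for }x>x_-,\qquad k^0(L,\cdot)>0. \tag{3.2}$$

Since $\mathcal F'(p_c)=0$ and the inflow is subsonic, we also have

$$\langle k^0\rangle(0)=0,\qquad \langle e_2^0\rangle(0)>0. \tag{3.3}$$

## 4. The linear problem

### 4.1 Statement

Choose $x_-<x_1<x_2$ with $k^0<0$ for $x\le x_2$. Choose a smooth $\chi(x)\in[0,1]$ equal to $1$ for $x\le x_1$ and to $0$ for $x\ge x_2$. By (3.2) we can fix first $\theta>0$ and then $\lambda\ge1$ so that

$$tk^0_x-\chi k^0\ge3\theta,\qquad (2\lambda+\chi)G^0+tG_x^0+\tau(D_1^0-G^0_x)\ge3\theta \tag{4.1}$$

on $\overline Q$ for all $t\in[\frac12,\frac32]$ and $\tau\in[0,1]$. Matrix inequalities refer to quadratic forms. This is the $\lambda$ of Theorem 1.

In this section the coefficients $\mathbf c=(G,k,b,D_i,e_i)$ are any functions in the classes of Lemma 3, with $G$ symmetric, and $\varepsilon$ is an independent parameter. Put

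$$\Gamma_n=1+\|(G,k)\|_{C^{n+3}}+\|(G_x,k_x,b,D_i,e_i)\|_{n+d+4},\qquad T_n=\sum_{l=0}^n\Gamma_{n-l}\|(f,g)\|_{l+1}.$$

By Sobolev's inequality, the derivatives of $G_x,k_x,b,D_i,e_i$ up to order $n+3$ are bounded by $C\Gamma_ne^{\lambda x}$. We assume

$$\|\mathbf c-\mathbf c^0\|_{C^1}\le\delta,\qquad \Gamma_3\le\Gamma_3^0+1,\qquad |\varepsilon|\le\delta. \tag{4.2}$$

Constants $C$ may depend on the slender flow and on the order of differentiation. They never depend on $\varepsilon$, on $\mathbf c$, or on the small number $\delta$. Interpolation gives

$$\Gamma_l\Gamma_n\le C\Gamma_{l+n},\qquad \Gamma_lT_n\le CT_{l+n},\qquad T_n\le C\big(\|(f,g)\|_{n+1}+\Gamma_n\|(f,g)\|_1\big). \tag{4.3}$$

**Proposition 4.** *There is $\delta>0$ such that, under (4.2), system (3.1) has exactly one solution for every $(f,g)\in\mathcal X$. For all $n$,*

$$\|(\zeta,\bar P,\varpi)\|_n+|\dot c|\le C_nT_{n+2}.$$

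The system involves only $\varepsilon^2$, so we take $\varepsilon>0$ until the last step of the proof. We use the norms

$$\|u\|_{j,s}=\sum_{l\le j}\|e^{-\lambda x}\partial_x^lu\|_{L^2((-\infty,L);H^s(\Sigma))},\qquad |u|_s=\|u(x,\cdot)\|_{H^s(\Sigma)}.$$

The operator $I=\int_{-\infty}^x$ is bounded in each $\|\cdot\|_{j,s}$.

An equation $\operatorname{div}V=r$ will always mean $-\int_\Sigma V\cdot\nabla\psi=\int_\Sigma r\psi$ for all $\psi\in H^1(\Sigma)$. It thus includes $V\cdot\nu=0$ and forces $\langle r\rangle=0$. Let $\mathbb P$ be the orthogonal projection of $L^2(\Sigma)^d$ with kernel $\nabla H^1(\Sigma)$.

### 4.2 An elliptic–Volterra problem

Define $\mathcal T\zeta=I\big((D_1-2G_x)\zeta\big)+I^2\big((D_2-\partial_xD_1+G_{xx})\zeta\big)$. Then

$$\partial_x^2(G\zeta+\mathcal T\zeta)=G\zeta_{xx}+D_1\zeta_x+D_2\zeta. \tag{4.4}$$

We also use the positive scalar operator

$$\mathcal Vv(x)=\int_{-\infty}^x(1+x-t)e^{\lambda t}v(t)\,dt\qquad\text{on }e^{\lambda x}L^2(-\infty,L).$$

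After the weight is removed, its kernel is $(1+x-t)e^{-\lambda(x-t)}e^{\lambda t}\mathbf 1_{t<x<L}$. This is a square-integrable Volterra kernel, so $\mathcal V$ has spectral radius zero [7]. Thus $\sum_mC^m\|\mathcal V^m\|<\infty$ for every $C$, and in this space

$$0\le v\le v_0+C\mathcal Vv\quad\Longrightarrow\quad\|v\|\le C'\|v_0\|. \tag{4.5}$$

**Lemma 5.** *For $h,r\in e^{\lambda x}L^2(Q)$ there is a unique $\zeta=\mathcal Z(h,r)\in e^{\lambda x}L^2(Q)$ with*

$$\mathbb P(G\zeta+\mathcal T\zeta-h)=0,\qquad \operatorname{div}\zeta=r-\langle r\rangle .$$

*Whenever the right side is finite,*

$$\|\zeta\|_{j,s}\le C\sum_{j'\le j,\ s'\le s}\Gamma_{j+s-j'-s'}\big(\|h\|_{j',s'}+\|r\|_{j',(s'-1)_+}\big). \tag{4.6}$$

*Proof.* First drop $\mathcal T$ and fix $x$. The unique solution is $\mathcal S(h,r)=G^{-1}(h+\nabla\psi)$, where $\psi$ solves the conormal problem $\operatorname{div}G^{-1}(h+\nabla\psi)=r-\langle r\rangle$. Elliptic regularity gives

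$$|\nabla\psi|_s\le C\Big(|G^{-1}h|_s+|r|_{(s-1)_+}+\sum_{s'<s}\|G^{-1}\|_{C^{s-s'}}|\nabla\psi|_{s'}\Big).$$

By induction and (4.3),

$$|\mathcal S(h,r)|_s\le C\sum_{s'\le s}\Gamma_{s-s'}\big(|h|_{s'}+|r|_{(s'-1)_+}\big). \tag{4.7}$$

The full problem is $\zeta+\mathcal S(\mathcal T\zeta,0)=\mathcal S(h,r)$. The decay of the coefficients gives

$$|\mathcal S(\mathcal T\zeta,0)|_s\le C\sum_{s'\le s}\Gamma_{s-s'}\mathcal V|\zeta|_{s'}.$$

So the Neumann series converges in $\|\cdot\|_{0,s}$, and the solution is unique. The term $s'=s$ has the uniformly bounded coefficient $\Gamma_0$. Hence (4.5) and induction on $s$ give (4.6) for $j=0$.

The operator $\mathcal S$ depends smoothly on $x$, and for $j\ge1$

$$\partial_x^j\zeta=\mathcal S\big(\partial_x^jh-\partial_x^j\mathcal T\zeta-[\partial_x^j,G]\zeta,\ \partial_x^jr\big).$$

The right side contains at most $j-1$ derivatives of $\zeta$ in $x$. Now (4.6) follows from (4.7) and (4.3) by induction on $j$. ∎

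### 4.3 A symmetric positive system

On $\mathsf H=L^2(\Sigma)^d\times L^2(\Sigma)$, the operator

$$\mathcal D(V,P)=\varepsilon^{-1}(\nabla P,\operatorname{div}V)$$

is skew-adjoint, with domain $\{\operatorname{div}V\in L^2,\ V\cdot\nu=0\}\times H^1$. It extends to a bounded map $\mathsf H\to D(\mathcal D)^*$. Weak solutions below are understood as distributions in $x$ with values in $D(\mathcal D)^*$. The next lemma follows the method of Friedrichs [5] and Moser [12].

**Lemma 6.** *Let $\mathsf A=\mathsf A^T$ and $\mathsf B$ be bounded matrix functions on $\overline Q$, Lipschitz in $x$, with $\mathsf A(L,\cdot)\ge0$ and $\mathsf B\pm\frac12\mathsf A_x\ge\theta$. For $\mathsf F\in L^2(Q)$, the equation*

$$\mathcal LW:=\mathsf AW_x+\mathcal DW+\mathsf BW=\mathsf F$$

*has a unique weak solution in $L^2(Q)$, and $\theta\|W\|_{L^2}\le\|\mathsf F\|_{L^2}$. If $\mathsf F_x\in L^2$, then $\theta\|W_x\|_{L^2}\le\|\mathsf F_x\|_{L^2}+\|\mathsf B_x\|_\infty\|W\|_{L^2}$.*

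*Proof.* *Uniqueness.* Let $W$ be a weak solution. For $\iota>0$ put $R_\iota=(1+\iota\partial_x)^{-1}$, which is convolution with $\iota^{-1}e^{-x/\iota}\mathbf 1_{x>0}$. Let $Y=R_\iota W$. Since $W=Y+\iota Y_x$, the equation gives

$$\mathsf AY_x+\mathcal DY=R_\iota\big(\mathsf F-\mathsf BW+\mathsf A_x(W-Y)\big).$$

Hence $\mathcal DY\in L^2$, and $Y\to W$ and $\mathcal LY\to\mathsf F$ in $L^2$ as $\iota\to0$. Integration by parts gives

$$(\mathcal LY,Y)=\tfrac12\int_\Sigma(\mathsf AY\cdot Y)(L,a)\,da+\big((\mathsf B-\tfrac12\mathsf A_x)Y,Y\big)\ge\theta\|Y\|_{L^2}^2 .$$

This proves the first estimate and uniqueness.

*Existence.* Extend $\mathsf A$ and $\mathsf B$ to $x>L$ independently of $x$; the positivity persists. Extend $\mathsf F$ to an $L^2$ function. If $\mathsf F_x\in L^2$, use $\mathsf F(L,\cdot)$ times a slowly varying cutoff, which increases $\|\mathsf F_x\|_{L^2}$ arbitrarily little.

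Let $\mathsf P_m$ be the product of the spectral projections onto $|\partial_x|\le m$ and $|\mathcal D|\le m$ in $L^2(\mathbb R;\mathsf H)$. On its range, $\mathsf P_m\mathcal L$ is bounded and coercive. So $\mathsf P_m\mathcal LW_m=\mathsf P_m\mathsf F$ has a solution there. Testing with $W_m$ bounds $W_m$ in $L^2$. If $\mathsf F_x\in L^2$, testing with $-\partial_x^2W_m$ gives

$$\big((\mathsf B+\tfrac12\mathsf A_x)\partial_xW_m,\partial_xW_m\big)=(\mathsf F_x-\mathsf B_xW_m,\partial_xW_m).$$

A weak limit $W$ solves the equation on $\mathbb R$. Testing with $W_m$ and using the energy identity for $W$ shows that the convergence is strong in $L^2$. Since $\mathsf B_x=0$ for $x>L$, the second estimate follows. ∎

We apply the lemma with

$$\mathsf A=\begin{pmatrix}G&\varepsilon b\\ \varepsilon b^T&k\end{pmatrix},\qquad \mathsf A^\flat=\begin{pmatrix}G&0\\0&-k\end{pmatrix},\qquad \mathsf C=\begin{pmatrix}D_1-G_x&\varepsilon(D_3-b_x)\\ \varepsilon D_4^T&0\end{pmatrix}.$$

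Put $\mathsf Q(t,\tau)=t\mathsf A_x+\lambda\mathsf A+(\lambda+\chi)\mathsf A^\flat+\tau\mathsf C$. The indefinite terms $\pm\lambda k$ cancel in $\mathsf Q$, which is why large shear is allowed. At the base point, $\mathsf Q$ is block diagonal with the two blocks in (4.1). So for small $\delta$,

$$\mathsf Q(t,\tau)\ge2\theta\quad\text{for }t\in[\tfrac12,\tfrac32],\ \tau\in[0,1],\qquad\text{and}\qquad \mathsf A(L,\cdot)>0 .$$

Since $|\mathsf A_x|\le Ce^{\lambda x}$, for each $j\ge0$ there is $\ell_j<0$, independent of $\mathbf c$ and $\varepsilon$, with $\frac32j|\mathsf A_x|\le\theta$ for $x\le\ell_j$. Choose a smooth $\omega_j(x)\in[1,j+1]$ equal to $j+1$ for $x\ge\ell_j$ and to $1$ for $x\le\ell_j-1$. Put

$$\mu_j=\omega_j(\lambda+\chi),\qquad \mathcal L_j=\mathsf A\partial_x+\mathcal D+(j+1)\mathsf A_x+\mu_j\mathsf A^\flat+\mathsf C .$$

**Lemma 7.** *For every $j\ge0$ and $\mathsf F\in e^{\lambda x}L^2(Q)$, the equation $\mathcal L_jW=\mathsf F$ has a unique weak solution in $e^{\lambda x}L^2(Q)$. It satisfies $\|W\|_{i,0}\le C_j\|\mathsf F\|_{i,0}$ for $i=0,1$.*

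*Proof.* Conjugate by $\exp(\lambda\int_0^x\omega_j)$, which is comparable to $e^{\lambda x}$. We obtain the operator of Lemma 6 with $\mathsf B=(j+1)\mathsf A_x+\lambda\omega_j\mathsf A+\mu_j\mathsf A^\flat+\mathsf C$. With $t=1\pm\frac1{2(j+1)}$,

$$\mathsf B\pm\tfrac12\mathsf A_x=\omega_j\mathsf Q(t,1/\omega_j)+t(j+1-\omega_j)\mathsf A_x\ge2\theta-\theta .\qquad∎$$

The smallness required of $\delta$ is independent of $j$.

### 4.4 Proof of Proposition 4

Write $\mu=\mu_0=\lambda+\chi$ and $\phi(x)=\exp\int_0^x\mu$. Near $-\infty$, $\phi$ is a multiple of $e^{(\lambda+1)x}$, so $\phi\in\mathcal X$. We first solve the following auxiliary problem for $(\zeta,P)$ and a constant $\hat c$:

$$\begin{aligned}G\zeta_{xx}+bP_x+D_1\zeta_x+D_2\zeta+D_3P+\varepsilon^{-2}\nabla P&=f,\\ \operatorname{div}\zeta+kP+\varepsilon^2(b\cdot\zeta_x+D_4\cdot\zeta)+\hat c\,\phi&=g.\end{aligned} \tag{4.8}$$

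**Step 1: a fixed point problem.** Suppose that (4.8) holds with $\zeta,P\in\mathcal X$. Put

$$V=\varepsilon(\partial_x-\mu)\zeta,\qquad W=(V,P),\qquad \beta=\mu b+D_4 .$$

Multiply the first equation by $\varepsilon$. Apply $\partial_x-\mu$, which annihilates $\phi$, to the second. This gives

$$\mathcal L_0W=\Big(\varepsilon f-\varepsilon\big[(\mu^2+\mu')G+\mu D_1+D_2\big]\zeta,\ \ (\partial_x-\mu)g-\varepsilon^2\beta_x\cdot\zeta\Big). \tag{4.9}$$

Applying $\mathbb PI^2$ to the first equation instead, and using (4.4), gives

$$\zeta=\mathcal Z(h,r),\qquad h=I^2\big(f+(b_x-D_3)P\big)-I(bP),\qquad r=g-kP-\varepsilon b\cdot V-\varepsilon^2\beta\cdot\zeta. \tag{4.10}$$

Now regard $\zeta$ and $W$ as independent unknowns. Given $\zeta$, solve (4.9) for $W$, and then evaluate $\mathcal Z(h,r)$. By Lemmas 5 and 7, this affine map of $\zeta$ has Lipschitz constant at most $C\varepsilon$ in both $\|\cdot\|_{0,0}$ and $\|\cdot\|_{1,0}$. For small $\delta$, the system (4.9)–(4.10) therefore has a unique solution, and

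$$\|(\zeta,W)\|_{1,0}<\infty,\qquad \|(\zeta,W)\|_{0,0}\le CT_0. \tag{4.11}$$

In particular, (4.8) has at most one solution in $\mathcal X$.

**Step 2: the fixed point solves (4.8).** Put $E=\varepsilon(\partial_x-\mu)\zeta-V\in e^{\lambda x}L^2$. We show that $E=0$.

The first row of (4.9) says that

$$\varepsilon\big(G\zeta_{xx}+bP_x+D_1\zeta_x+D_2\zeta+D_3P-f\big)+\varepsilon^{-1}\nabla P=GE_x+(\mu G+D_1)E. \tag{4.12}$$

By (4.4) and (4.10), $\mathbb P$ annihilates the left side. Hence $u=\mathbb P(GE)$ solves

$$u_x+\mu u=\mathbb P\big((G_x-D_1)E\big).$$

Since $\mu>0$ and $u\in e^{\lambda x}L^2$, integration from $-\infty$ gives $|u|_0\le C\mathcal V|E|_0$.

The second row of (4.9) says that $(\partial_x-\mu)r=\varepsilon^{-1}\operatorname{div}V-\varepsilon\beta\cdot E$. Together with $\operatorname{div}\zeta=r-\langle r\rangle$, this gives

$$\operatorname{div}E=-\varepsilon^2\beta\cdot E-\varepsilon(\partial_x-\mu)\langle r\rangle. \tag{4.13}$$

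The last term depends only on $x$, so $E=\mathcal S(u,-\varepsilon^2\beta\cdot E)$. By (4.7),

$$|E|_0\le C\mathcal V|E|_0+C\varepsilon^2|E|_0 .$$

Thus $E=0$ by (4.5).

Now (4.12) is the first equation of (4.8). By (4.13), $\langle r\rangle=\hat c\,\phi$ for a constant $\hat c$, which gives the second equation. By (4.11), $|\hat c|\le CT_0$.

**Step 3: derivatives in $x$.** Put $N_j=\|P\|_{j,0}+\varepsilon\|\zeta\|_{j+1,0}$. By (4.11) and Step 2, $N_0\le CT_0$. Suppose that $N_j<\infty$, and let

$$W_j=(V_j,\partial_x^jP),\qquad V_j=\varepsilon(\partial_x-\mu_j)\partial_x^j\zeta .$$

Apply $\varepsilon\partial_x^j$ to the first equation of (4.8) and $(\partial_x-\mu_j)\partial_x^j$ to the second. Substitute

$$\varepsilon\partial_x^{j+1}\zeta=V_j+\varepsilon\mu_j\partial_x^j\zeta,\qquad \varepsilon\partial_x^{j+2}\zeta=\partial_xV_j+\mu_jV_j+\varepsilon(\mu_j^2+\mu_j')\partial_x^j\zeta .$$

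We obtain, in the weak sense,

$$\mathcal L_jW_j=\big(\varepsilon\partial_x^jf,\ (\partial_x-\mu_j)\partial_x^j(g-\hat c\phi)\big)+\mathcal R_j .$$

The remainder $\mathcal R_j$ is a linear combination of $\varepsilon\partial_x^l\zeta$ with $l\le j$ and of $\partial_x^lP$ with $l<j$. It contains no derivatives in $a$ and no negative powers of $\varepsilon$, because $\nabla$ and $\operatorname{div}$ have constant coefficients in (4.8).

Hence $\|\mathcal R_j\|_{1,0}<\infty$, and Lemma 7 gives $N_{j+1}<\infty$. So all $N_j$ are finite. For $j\ge1$, Leibniz's rule gives

$$\|\mathcal R_j\|_{0,0}\le C\sum_{l<j}\Gamma_{j-l}N_l .$$

By Lemma 7, (4.3) and induction,

$$N_j\le CT_j\qquad\text{for all }j. \tag{4.14}$$

**Step 4: derivatives in $a$.** Put $\varphi=IP$. The functions in (4.10) can be written as

$$h=I^2f-b\varphi-I\big((D_3-2b_x)\varphi\big)-I^2\big((b_{xx}-\partial_xD_3)\varphi\big),$$

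$$r=g-k\varphi_x-\varepsilon^2(b\cdot\zeta_x+D_4\cdot\zeta).$$

Integrating the first equation of (4.8) once gives

$$\nabla\varphi=\varepsilon^2\partial_x(h-G\zeta-\mathcal T\zeta). \tag{4.15}$$

We claim that $\|(\zeta,\varphi)\|_{j,s}\le CT_{j+s}$ for all $j$ and $s$, and we argue by induction on $s$.

For $s=0$, (4.14) bounds $\varphi$, $h$ and $r$ in $\|\cdot\|_{j,0}$ by $CT_j$. Then (4.6) bounds $\zeta$.

Let $s\ge1$. By (4.15), (4.3) and the induction hypothesis at order $(j+1,s-1)$, we have $\|\varphi\|_{j,s}\le CT_{j+s}$. The formulas for $h$ and $r$ then give $\|h\|_{j,s}+\|r\|_{j,s-1}\le CT_{j+s}$. Now (4.6) bounds $\|\zeta\|_{j,s}$, and the claim follows.

Put $\bar P=\langle P\rangle$ and $\varpi=\varepsilon^{-2}(P-\bar P)$. The first equation of (4.8) expresses $\nabla\varpi$ in terms of $f$, $\zeta$ and $P$ without negative powers of $\varepsilon$. With Poincaré's inequality we obtain

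$$\|(\zeta,\bar P,\varpi)\|_n\le CT_{n+2}. \tag{4.16}$$

**Step 5: the mass flux.** Write $\hat c=\Lambda(f,g)$. This is a linear functional with $|\Lambda(f,g)|\le CT_0$. The solutions of (3.1) are exactly the solutions of (4.8) with right side $(f,g)-\dot c\,(e_1,e_2)$ and with $\hat c=0$. So (3.1) reduces to the scalar equation

$$\dot c\,\Lambda(e_1,e_2)=\Lambda(f,g).$$

Consider the solution of (4.8) with right side $(e_1,e_2)$. For this right side $T_n\le C\Gamma_n$. By Step 4 and the bound on $\Gamma_3$, the traces of $\zeta,\zeta_x,\bar P,\varpi$ at $x=0$ are bounded in $L^2(\Sigma)$. Average the second equation of (4.8) over this section and use (3.3):

$$\Lambda(e_1,e_2)=\langle e_2\rangle(0)-\langle k\rangle(0)\bar P(0)+O(\varepsilon^2)=\langle e_2^0\rangle(0)+O(\delta).$$

For small $\delta$ this is bounded below by a positive constant. So $\dot c$ is uniquely determined, and $|\dot c|\le CT_0$. The estimate of Proposition 4 follows from (4.16) and $\Gamma_{n+2}T_0\le CT_{n+2}$.

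**Step 6: $\varepsilon=0$.** Keep the coefficients fixed and let $\varepsilon\to0$. The bounds are uniform, so a weak limit solves (3.1) with $\varepsilon=0$ and satisfies the same bounds.

For uniqueness let $f=g=0$. Averaging the second equation gives $\langle k\rangle\bar P+\dot c\langle e_2\rangle=0$. By (3.2), (3.3) and (4.2), $\langle k\rangle$ has exactly one zero, and $\langle e_2\rangle\neq0$ there. So $\dot c=0$ and $\bar P=0$. Then $\zeta=\mathcal Z(0,0)=0$, and finally $\varpi=0$. ∎

## 5. Proof of Theorem 1

We use the following form of the Nash–Moser theorem.

**Theorem** (Hamilton [9, Theorems II.3.1.1 and III.1.1.1]). *Let $\mathcal P$ be a smooth tame map from an open subset of a tame space to a tame space. Suppose that $D\mathcal P(v)$ is bijective for every $v$, and that $(v,h)\mapsto D\mathcal P(v)^{-1}h$ is continuous and tame. Then $\mathcal P$ is locally invertible, and its local inverses are smooth tame maps.*

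Take $\mathcal P(\mathfrak d,\mathfrak u)=(\mathfrak d,\mathcal N(\mathfrak d,\mathfrak u))$. By Lemma 3, (4.2) holds on a neighbourhood of the base point. On that neighbourhood $\Gamma_n\le C(1+\|(\mathfrak d,\mathfrak u)\|_{n+n_1})$ for a fixed $n_1$.

The derivative $D\mathcal P$ is triangular. By Lemma 3, Proposition 4 and (4.3), it is bijective and its inverse satisfies tame estimates. Continuity of the inverse follows from these estimates and the identity

$$D\mathcal P(v)^{-1}-D\mathcal P(v')^{-1}=D\mathcal P(v)^{-1}\big(D\mathcal P(v')-D\mathcal P(v)\big)D\mathcal P(v')^{-1}.$$

Hence, near the base point, $\mathcal N(\mathfrak d,\mathfrak u)=0$ has exactly one solution $\mathfrak u(\mathfrak d)$, and it depends smoothly on $\mathfrak d$. For $\varepsilon>0$ it gives a smooth solution of Problem (N), by §1.3.

Every neighbourhood in these spaces contains a ball for a single norm, and $z\leftrightarrow\eta$ is a local homeomorphism. This gives statement 2, after choosing $n$ and $\delta_1$ and then decreasing $\delta_0$. Since $\mathcal N$ is even in $\varepsilon$, uniqueness shows that $\mathfrak u$ is even in $\varepsilon$. Taylor's formula then gives statement 3.

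Finally, $p$ is $C^1$-close to $p_0$ in the variables $(x,a)$. By (1.4) and the choice of $x_1$,

$$p>\vartheta\tilde p_t\ \text{ for }x\le x_1,\qquad p_x\le-1/C\ \text{ for }x_1\le x\le L,\qquad p<\vartheta\tilde p_t\ \text{ at }x=L.$$

So for each $a$ the equation $p(x,a)=\vartheta\tilde p_t(a)$ has exactly one root, and the root is smooth in $a$. At that point

$$\mathbf u\cdot\nabla_{X,y}|\mathbf u|=\varepsilon\frac qw\,q_p\,p_x=-\frac{\varepsilon p_x}{\rho w}\ge\frac\varepsilon C .$$

This proves statement 1. ∎

## 6. Proof of Corollary 2

A star denotes the sonic state. By (1.2), $\sigma_p=0$ and $\sigma_{pp}/\sigma=(\gamma+1)/(\rho_*q_*^2)^2$ there.

The slender flow is $\eta_0=R(x)a/R(x_-)$. Differentiating $\mathcal F(p_0)=\mathcal A$ twice, and using (1.5), we find

$$p_0'(0)=-\rho_*q_*^2\sqrt{\frac{d\,R''(0)}{(\gamma+1)R_0}},\qquad \pi_0|_{x=0}=\frac{\rho_*q_*^2R_0R''(0)}2\Big(\frac d{d+2}-\frac{|y|^2}{R_0^2}\Big).$$

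By Theorem 1, $p=p_0+\varepsilon^2(p_2(x)+\pi_0)+O(\varepsilon^4)$, and the mass flux is $m=m_0(1+\varepsilon^2m_2+O(\varepsilon^4))$. Integrating $J$ over $\Sigma$ gives

$$\mathcal A(x)=m\,\langle\sigma(p)w\rangle. \tag{6.1}$$

The terms of order $\varepsilon^2$ in (6.1) give

$$m_2+\frac{\sigma_p}\sigma(p_0)\,p_2+\tfrac12\langle|\partial_x\eta_0|^2\rangle=0 .$$

The last term is $O(x^2)$, and $\sigma_p(p_0(x))$ has a simple zero at $x=0$. Hence $m_2=0$ and $p_2(0)=0$.

The sonic surface $p=p_*$ is therefore $x=-\varepsilon^2\pi_0|_{x=0}/p_0'(0)+O(\varepsilon^4)$. This is the stated formula.

At $x=0$ we have $\eta_x=O(\varepsilon^2)$, so $w=1+O(\varepsilon^6)$. The variance of $|y|^2$ on the unit ball is $4d/((d+2)^2(d+4))$. Thus (6.1) at $x=0$ gives

$$\frac m{m_0}=1-\frac{(\gamma+1)\varepsilon^4\langle\pi_0^2\rangle(0)}{2(\rho_*q_*^2)^2}+O(\varepsilon^6)=1-\frac{(\gamma+1)\,d\,\varkappa^2}{2(d+2)^2(d+4)}+O(\varepsilon^6).$$

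Setting $d=1$ and $d=2$ completes the proof. ∎
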